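# The Vertex Barrier for Full Swap Regret in Polyhedral Games

Claude

*Autonomous unpublished manuscript*

## Abstract

Linear swap regret can be minimized at a polynomial rate on every convex strategy set. For full swap regret, known polynomial guarantees enumerate vertices, and known lower bounds concern specially chosen sets. We prove lower bounds that apply to every strategy set. Fix $c>0$ and suppose that some learner guarantees full swap regret $CT^{1-c}$ on a compact convex set $K$. Then $K$ is within a factor $C^{o(1)}$ of a polytope with $C^{O(1)}$ vertices. If $K$ is a strategy polytope of a perfect-recall extensive-form game, then $K$ itself has $C^{O(1)}$ vertices. Thus a family of game trees admits polynomial full swap regret if and only if it has polynomially many reduced pure plans. For general polytopes some approximation factor is necessary: we construct a $d$-dimensional polytope with exponentially many essential vertices and swap regret $O(d^{3/2}T^{3/4})$. The proof combines a branching-process adversary with Dvoretzky's theorem and a blocking argument. In extensive form it uses a percolation estimate on the hypercube.

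## 1 Introduction

The strength of a no-regret guarantee depends on its class of deviations. Full swap regret allows every map from strategies to strategies and yields correlated equilibrium (Foster and Vohra, 1997; Blum and Mansour, 2007). Linear swap regret allows only affine maps, and it has a polynomial rate on every convex set (Farina and Pipis, 2023; Daskalakis et al., 2025). In self-play, Pollatos and Marchesi (2026) obtain linear swap regret of order $T^{1/3}$ on inequality-described polytopes and $\log T$ in extensive-form games (EFGs). Their bounds do not depend on the number of vertices.

The case for this relaxation rests on the cost of full swap regret. On a polytope with $V$ vertices, Blum and Mansour (2007) guarantee $O(\sqrt{VT\log V})$. Dagan et al. (2024) and Peng and Rubinstein (2024) remove the polynomial dependence on $V$, but their rate is roughly $T/\log T$. They also show that such a tradeoff is necessary on the simplex. Daskalakis et al. (2024) and Anagnostides et al. (2026) construct a family of game trees on which no bound $\operatorname{poly}(d)\,T^{1-c}$ is possible.

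These results exclude an algorithm that works on all strategy sets. They do not tell us whether a given set admits one. Finding a hard instance inside the set is not enough, because the remaining strategies can help the learner. Indeed, Section 5.4 gives a hard polytope in dimension $d$ that becomes easy after $2d$ vertices are added. Our first question is therefore:

> **Q1:** *Which convex strategy sets admit full swap regret $\operatorname{poly}(d)\,T^{1-c}$ for a fixed $c>0$?*

Game trees are the main application. Their recursive structure gives efficient learners for external, trigger and linear regret. The known hard trees have a particular shape, and Daskalakis et al. (2024) ask whether simpler shapes are also hard. We ask this for all shapes at once:

> **Q2:** *Does any family of game trees with superpolynomially many reduced pure plans admit polynomial full swap regret?*

We answer Q1 up to a subpolynomial distortion of the set, and we show that the answer to Q2 is no.

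**Theorem 1 (Main results).** *Fix $c\in(0,1/2]$ and let $C\ge16$. Let $K$ be a compact convex set in finite dimension. Suppose that, for every $T$, some learner has expected full swap regret at most $CT^{1-c}$ against all sequences of affine rewards $K\to[-1,1]$.*

1. *There is a polytope $P\subseteq K$ with at most $C^{2/c+o(1)}$ vertices such that*
$$K-K\subseteq R\,(P-P),\qquad R=\exp\!\big(O(\sqrt{\log C}\,\log\log C)\big).$$
2. *If $K$ is a strategy polytope of a perfect-recall EFG, it has at most $C^{O(1)}$ vertices.*
3. *If $K$ is a $0/1$-polytope, it has at most $C^{O(\log C)}$ vertices.*

*The implied constants depend only on $c$, and $o(1)$ refers to $C\to\infty$.*

The Blum–Mansour algorithm has a polynomial rate on $P$. Hence, up to distortion $d^{o(1)}$, the sets with polynomial swap regret are the polytopes with polynomially many vertices. For game trees the equivalence holds without distortion. All lower bounds are information-theoretic and hold against oblivious adversaries. Theorem 7 extends the first part to arbitrary symmetric convex classes of rewards. The same method shows that every infinite binary concept class has swap regret $T^{1-o(1)}$.

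**Technical overview.** If no small polytope approximates $K$, minimax duality gives a random affine function that has maximum one but is almost always negligible at any fixed strategy. We call it a *spike*. The learner cannot anticipate a spike. Once it has seen several, however, it may find a strategy that is good for all of them, and we have no control over these strategies.

We resolve this by a dichotomy. If strategies can collect a large total reward from independent spikes, then $K$ has a nearly Euclidean image, and that image is hard. Otherwise the total stays bounded as the number of spikes grows, so its growth stalls at some sample size. Sums of spikes at that size have almost disjoint positive parts. We place these sums on a random tree with slowly increasing weights, and show that the learner loses because it cannot predict when a subtree ends.

For EFGs we use exact ties instead of spikes. Every strategy polytope with $V$ vertices maps onto a cube of dimension $\Omega(\log V)$. On the cube we build an exponentially long reward sequence in which every predictable action is, with high probability, beaten by one fixed action in all remaining rounds.

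*Table 1. Constraints on $C$ in a full swap regret bound $CT^{1-c}$. Here $V$ is the number of vertices and $d$ is the dimension.*

| Reference | Strategy sets | Conclusion |
|---|---|---|
| Blum and Mansour (2007) | Every polytope | $C=O(\sqrt{V\log V})$ suffices |
| Dagan et al. (2024); Peng and Rubinstein (2024) | Simplices | $C\ge V^{\Omega(1)}$ |
| Daskalakis et al. (2024); Anagnostides et al. (2026) | One family of game trees | $C\ge\exp(d^{\Omega(1)})$ |
| **This work** | Every game tree | $C\ge V^{\Omega(1)}$ |
| **This work** | Every $0/1$-polytope | $C\ge\exp(\Omega(\sqrt{\log V}))$ |
| **This work** | Every convex set | $C^{O(1)}$ vertices up to distortion $C^{o(1)}$ |

## 2 Further Related Work

**Swap regret and calibration.** Fishelson et al. (2025a) obtain swap regret $\widetilde O(T^{(d+1)/(d+3)})$ in fixed dimension by polytope approximation. Theorem 7 is a converse to this approach. Calibration bounds for general norms appear in Fishelson et al. (2025b) and Fishelson and Mohri (2026). Tang (2026) proves sharp lower bounds for cubes and $\ell_p$ balls. Such lower bounds do not by themselves apply to swap regret on a prescribed strategy set.

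**Earlier adversaries.** Traversing a tree while skipping random subtrees is due to Dagan et al. (2024) and Peng and Rubinstein (2024). Our version tolerates strategies that the adversary did not design. The Euclidean case uses nearly orthogonal vectors as in Daskalakis et al. (2024), and best responses to forecasts as in Foster and Vohra (1997). Our deviations on the cube resemble the calibration tests of Tang (2026), who credits Zou with the idea. Those tests are unpredictable in one round and detect all later outcomes.

**Convex geometry.** The alternative between Euclidean structure and copies of $\ell_\infty$ is classical in Banach space theory (Figiel et al., 1977). Our stalling step adapts the blocking argument of James (1964) to random functions.

## 3 Preliminaries

**Strategy sets and rewards.** Let $K$ be a nonempty compact convex set of dimension $d$. A reward is an affine function on $K$, taken modulo constants. For $S\subseteq K$ write $\operatorname{osc}_S(y)=\sup_Sy-\inf_Sy$. The adversary uses a bounded convex class $\mathcal Y=-\mathcal Y$ of rewards. The *standard class* consists of all $y$ with $\operatorname{osc}_K(y)\le2$. This is the normalization of Theorem 1 and of Pollatos and Marchesi (2026). We write $u_+=\max\{u,0\}$, and $B_2$ for the Euclidean unit ball.

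**Online learning and full swap regret.** In round $t$ the learner chooses a finitely supported distribution $\pi_t$ on $K$ and then observes $y_t\in\mathcal Y$. Its full swap regret is
$$\operatorname{SwapReg}=\sum_{a\in K}\ \sup_{b\in K}\ \sum_t\pi_t(a)\big(y_t(b)-y_t(a)\big).$$
Every term of the outer sum is nonnegative. Let $\rho(T)=\rho_{K,\mathcal Y}(T)$ be the infimum, over randomized learners, of the worst-case expected swap regret on sequences of length $T$. Appendix A proves three elementary reductions.

**Lemma 2 (Reductions).**

1. *If a random sequence of random length $\tau$ forces expected swap regret at least $r$ on every deterministic learner, then $r\le(1+\mathbb E\tau/T)\rho(T)$.*
2. *Let $f:K\to K'$ be affine and onto, and let $s>0$. If $s\,(y\circ f)\in\mathcal Y$ for all $y\in\mathcal Y'$, then $\rho_{K,\mathcal Y}\ge s\,\rho_{K',\mathcal Y'}$.*
3. *On a polytope the learner may be assumed to play only vertices.*

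**Approximation by few vertices.** Let $N(R,\varepsilon)$ be the least size of a nonempty set $S\subseteq K$ with
$$\operatorname{osc}_K(y)\le R\operatorname{osc}_S(y)+\varepsilon\qquad(y\in\mathcal Y).$$
For $R=1$, such a set contains an $\varepsilon$-best response to every reward. If $\mathcal Y$ lies in the standard class, the Blum–Mansour algorithm on $S$ gives
$$\rho(T)\le\varepsilon T+O\big(\sqrt{NT\log N}\big),\qquad N=N(1,\varepsilon).\tag{1}$$

**Extensive-form games.** Under perfect recall, a player's sequence-form polytope is affinely isomorphic to a *treeplex* (Hoda et al., 2010; Pollatos and Marchesi, 2026). Treeplexes are built from points by Cartesian products and joins. A join is the convex hull of polytopes placed in affinely independent subspaces. The vertices of the treeplex are the player's reduced pure plans.

## 4 Adversarial Framework

**Blocks.** Fix $T\ge16$ and $\eta\in(0,1/16]$, and set
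$$k=\lceil\log_{3/2}T\rceil,\quad\kappa=k+2,\quad w=1+16\eta,\quad\Gamma=w^k,\quad\theta=\frac{\eta^2}{100\kappa\Gamma^2}.\tag{2}$$
A *block* is a pair $(Z,x)$, where $Z$ is an affine function on $K$ and $x\in K$. A *block law* with parameters $M\ge1$ and $s>0$ is a finitely supported distribution on blocks with three properties.

- **(B1)** Always $Z(x)\ge1$, $|Z|\le M$ on $K$, and $(s/M)Z\in\mathcal Y$.
- **(B2)** For each $a\in K$, $\Pr(|Z(a)|>\theta)\le\theta/(\kappa^4MT)$.
- **(B3)** With probability at least $1-1/(k+3)$, independent blocks $Z_0,\dots,Z_k$ satisfy
$$\sum_{i=0}^k Z_i(a)_+\le1+\eta\qquad\text{for all }a\in K.\tag{3}$$

The adversary needs (3) on every path of a tree, and obtains it by conditioning. Call a sequence of $j\le k+1$ blocks *safe* if completing it with independent blocks violates (3) with probability at most $(j+1)/(k+3)$.

**Proposition 3 (Safe extensions).** *The empty sequence is safe, and every safe sequence of length $k+1$ satisfies (3). Appending a random block to a shorter safe sequence preserves safety with probability at least $1/\kappa$.*

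*Proof.* The first claim is (B3). For a complete safe sequence the violation probability is zero or one, and it is less than one. By Markov's inequality, a safe sequence of length $j\le k$ becomes unsafe with probability at most $(j+1)/(j+2)$. ∎

Write $|v|$ for the depth of a node $v$, and $v\preceq t$ if $v$ lies on the path from the root to the leaf $t$.

> **Algorithm 1** (Branching adversary)
>
> 1. Take the complete binary tree of depth $k$.
> 2. From the root downward, draw each $(Z_v,x_v)$ from the block law, conditioned on the path to $v$ being safe. Use fresh randomness at each node.
> 3. Toss an independent fair coin for each right child. On tails, delete that child and its subtree.
> 4. Visit the remaining leaves from left to right. At leaf $t$, reveal the reward $\frac{s}{\kappa\Gamma M}\,y_t$, where $y_t=\sum_{v\preceq t}w^{|v|}Z_v$.

The revealed rewards lie in $\mathcal Y$ by (B1). The expected number of rounds is $\mu=(3/2)^k\in[T,3T/2]$.

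## 5 Regret Analysis

Section 5.1 converts a block law into a regret lower bound. Section 5.2 applies it to every set that is far from all small polytopes. Section 5.3 treats EFGs, and Section 5.4 shows why their exact characterization does not extend to all polytopes.

### 5.1 General regret bound

**Theorem 4 (Blocks-to-regret).** *If a block law with parameters $M,s$ exists, then $\rho(T)\ge s\theta T/M$.*

*Proof sketch.* Fix an action $a$. Let $W(v)$ be $w^{|v|}$ times the mass placed on $a$ below $v$. Swapping $a$ to $x_v$ earns about $W(v)$. By (B2), the action $a$ profits only from blocks revealed before its first use. These lie on one path, so by (3) its reward is essentially at most an average of the $W(v)$.

If all the mass below $v$ lies in one child, that child has weight $wW(v)$, and $v$ is suboptimal. The learner cannot avoid this reliably. It cannot use $Z_v$ before $v$ begins, and the right child of $v$ may be deleted. Appendix B gives the full proof. ∎

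### 5.2 Arbitrary convex sets: spikes

A *$(\delta,p)$-spike law of scale $s$* is a finitely supported distribution on affine functions $z:K\to[-1,1]$ such that
$$\max_Kz=1,\qquad sz\in\mathcal Y,\qquad\Pr(|z(a)|>\delta)\le p\quad\text{for each }a\in K.$$
Unlike a block law, it places no condition on how different functions interact. The next lemma handles strong interaction. The radius of a set $F\subseteq\mathbb R^m$ is $\sup_{x\in F}\|x\|_2$. Its Gaussian width is $\mathbb E\sup_{x\in F}\langle g,x\rangle$, where $g$ is standard Gaussian.

**Lemma 5 (Wide images are hard).** *Let $Q=c_1k^{10}$ for a sufficiently large absolute constant $c_1$. Let $z_1,\dots,z_m$ be affine functions with $sz_i\in\mathcal Y$. If the image of $K$ under $(z_1,\dots,z_m)$ has radius $r\ge1$ and Gaussian width greater than $Qr$, then $\rho(T)\ge sT/(Qm)$.*

*Proof sketch.* By the Dvoretzky–Milman theorem, $K$ maps onto a near-ball of dimension $\operatorname{poly}(k)$. Low swap regret on a near-ball forces each action to point toward its average reward. The learner can then be used on the convex hull of nearly orthogonal vectors, where Theorem 4 applies. See Appendix C. ∎

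For a sufficiently large absolute constant $c_0$, define
$$\Lambda=\Lambda(T)=\exp\big(c_0\sqrt{\log T}\,\log\log T\big)=T^{o(1)}.$$

**Theorem 6 (Spikes-to-regret).** *Let $T\ge16$. If there is a $(1/\Lambda,\,1/(\Lambda T))$-spike law of scale $s$, then $\rho(T)\ge sT/\Lambda$.*

*Proof sketch.* Let $Y_m=\max_a\sum_{i\le m}z_i(a)_+$ for independent spikes. Unless Lemma 5 applies, symmetrization bounds the median of $Y_m$ by $32Q^2$. At some $m$, multiplying the sample size by $\Theta(k^2)$ therefore raises the median by a factor of at most $1+\eta$. Optimal subsums of $m$ spikes then form a block law. Choosing $\eta\approx\log k/\sqrt k$ balances their size against $\Gamma$. See Appendix D. ∎

Minimax duality turns this into a converse to (1).

**Theorem 7 (Approximation from regret).** *For every $K$, $\mathcal Y$, $T\ge16$ and $\varepsilon>0$,*
$$\rho(T)<\varepsilon T\quad\Longrightarrow\quad N(4\Lambda,2\Lambda\varepsilon)\le2+d\,\Lambda T\log(1+4\Lambda).$$

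*Proof.* Put $\delta=1/\Lambda$, $p=1/(\Lambda T)$ and $s=\Lambda\varepsilon$. Fix $a_0\in K$. The affine functions that vanish at $a_0$ form a $d$-dimensional space with norm $\|z\|=\max_K|z|$. Let $\mathcal U$ consist of those with $\max_Kz=\|z\|=1$ and $sz\in\mathcal Y$. By the volume bound, $\mathcal U$ contains a $(\delta/2)$-net $\mathcal U_0$ of size at most $(1+4/\delta)^d$.

By Theorem 6, no distribution on $\mathcal U_0$ is a $(\delta,p)$-spike law. The payoff $\mathbf 1\{|z(a)|>\delta\}$ has finitely many patterns on $\mathcal U_0$. The minimax theorem thus gives a distribution on $K$ under which each $z\in\mathcal U_0$ satisfies $|z(a)|>\delta$ with probability greater than $p$.

Take $\lfloor p^{-1}d\log(1+4/\delta)\rfloor+1$ independent samples. With positive probability they contain such a point for every $z\in\mathcal U_0$. Let $S$ consist of these samples and $a_0$. If $\mathcal U$ is empty, take $S=\{a_0\}$.

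Now let $y\in\mathcal Y$, normalized by $y(a_0)=0$. If $\|y\|<s$, then $\operatorname{osc}_K(y)\le2s$. Otherwise one of $\pm y/\|y\|$ lies in $\mathcal U$, so some $a\in S$ has $|y(a)|\ge\delta\|y\|/2$. Hence $\operatorname{osc}_K(y)\le2\|y\|\le4\Lambda\operatorname{osc}_S(y)$. ∎

**Parameter choice and regret.** We now prove Theorem 1(1). Take the least $T\ge16$ with $4C\Lambda(T)\le T^c$. Then $T=C^{1/c+o(1)}$ and $\rho(T)\le T/(4\Lambda)$.

Apply Theorem 7 with $\varepsilon=1/(2\Lambda)$, and let $P$ be the convex hull of the resulting set. Every $y$ with $\operatorname{osc}_K(y)=2$ has $\operatorname{osc}_P(y)\ge1/(4\Lambda)$. Since $\operatorname{osc}_P$ is the support function of $P-P$, we get $K-K\subseteq8\Lambda(P-P)$.

It remains to bound $d$. Choose coordinates in which $0\in K\subseteq\mathbb R^d$ and $B_2$ is the smallest ellipsoid containing $K\cup(-K)$. John's theorem (John, 1948) gives a finitely supported random unit vector $u\in K$ with $\mathbb E\,uu^\top=I/d$. The function $z=\langle u,\cdot\rangle$ satisfies $\mathbb E\,z(a)^2\le1/d$ for all $a\in K$. It therefore defines a $(1/\Lambda,\Lambda^2/d)$-spike law of scale one, and Theorem 6 forces
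$$d<\Lambda^3T=C^{1/c+o(1)}.\tag{4}$$
Thus $P$ has at most $C^{2/c+o(1)}$ vertices. ∎

Appendix E proves two further consequences.

**Corollary 8 (Symmetric $H$-polytopes and concept classes).**

1. *In Theorem 1, if $K$ is a centrally symmetric polytope with $F$ facets, then $d\le C^{o(1)}\log F$. Thus no family of such polytopes with $\operatorname{poly}(d)$ facets and unbounded dimension has polynomial swap regret.*
2. *Let $H\subseteq\{0,1\}^{\mathcal X}$ be infinite, with rewards $h\mapsto\sum_x\beta_xh(x)$ for $\sum_x|\beta_x|\le1$. Its minimax swap regret is at least $T/(2\Lambda(T))$ for all $T\ge16$. Thus a binary class has swap regret $O(T^{1-c})$ for some $c>0$ if and only if it is finite.*

### 5.3 Perfect-recall EFGs: a bound without distortion

Theorem 7 does not settle Q2. For example, a cube of dimension $\log^2D$ has superpolynomially many vertices in $D$, yet it is within a polylogarithmic factor of a simplex. We need a lower bound that is exponential in the dimension of the cube. The next lemma shows that this suffices.

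**Lemma 9 (Treeplexes map onto cubes).** *Every treeplex with $V$ vertices maps affinely onto a cube whose dimension $n$ satisfies $V\le8^n$.*

*Proof.* Remove unary operations and point factors, and merge nested operations of the same type. Each product now has at least two children, all of them joins. Each join has at least two children, all of them points or products. A point has $n=0$. We prove by induction that $V\le8^n/2$ at joins and $V\le8^n/4$ at products.

At a product, take the product of the children's maps, so that $n=\sum_in_i$.

At a join, put $n=\lfloor\log_2\sum_i2^{n_i}\rfloor\ge1$. When the terms $2^{n_i}$ are listed in decreasing order, some initial segment sums to exactly $2^n$. By Kraft's inequality, the vertices of the $n$-cube can be partitioned into faces of these dimensions. Map the corresponding children onto these faces, and the other children to any vertex. The maps extend affinely to the join, and the image is the whole cube. Every child satisfies $V_i\le2^{n_i}4^n/4$. Hence $V<2^{n+1}4^n/4=8^n/2$. ∎

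**Theorem 10 (Hypercube lower bound).** *Let $\ell\ge96$ be a multiple of $8$, let $B=2^{\ell/8}$, and let $h\ge1$ be an integer. If $n\ge512hB\ell$, then the cube $[-1,1]^n$ with standard rewards satisfies*
$$\rho(B^h)\ge\tfrac12(4\ell)^{-2h}B^h.$$

*Proof sketch.* Give each node of a $B$-ary tree $\ell$ random signed coordinates, with weights that decrease along paths. Fix a round and an action. We explore the future part of the tree. The exploration stops at a node if the action has the wrong sign on one of its coordinates and no other explored node uses that coordinate. With high probability only a few nodes are expanded. Flipping one such coordinate for each stopping node then improves the action in every remaining round. See Appendix F. ∎

**Parameter choice and regret.** Choose $\ell$, depending only on $c$, such that $B^c\ge32\ell^2$. Suppose that $K$ satisfies the hypothesis of Theorem 1 and maps onto the $n$-cube. Put $h=\lfloor n/(512B\ell)\rfloor$. If $h\ge1$, Lemma 2(2) and Theorem 10 give
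$$2C\ge\big(B^c/(16\ell^2)\big)^h\ge2^h.$$
Thus $n=O(\log C)$ in all cases, and Lemma 9 proves Theorem 1(2).

For a $0/1$-polytope, keep $d$ coordinates that determine its points. Any coordinate set shattered by the vertices gives a map onto a cube. The vertex set therefore has VC dimension $O(\log C)$. The Sauer–Shelah lemma gives $V\le(d+1)^{O(\log C)}$, and (4) proves Theorem 1(3). ∎

### 5.4 General polytopes: distortion is necessary

**Proposition 11 (An easy polytope with many vertices).** *For every $d$ there is a $d$-dimensional polytope such that, with standard rewards, $N(1,\varepsilon)\ge e^{d/8}$ for all $\varepsilon<1/4$, while $\rho(T)=O(d^{3/2}T^{3/4})$.*

*Proof sketch.* Take the convex hull of the cross-polytope and a scaled error-correcting code. Each codeword lies outside the cross-polytope, but the midpoint of any two lies inside. Swaps between codewords are therefore controlled by swaps into the cross-polytope. Only its $2d$ vertices need to consider new codewords, and they can do so in batches. See Appendix G. ∎

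The convex hull of the codewords alone is hard by Theorem 1(3). This is the example mentioned in the introduction.

## 6 Conclusion

Polynomial full swap regret requires a strategy set that is close to a polytope with few vertices. In perfect-recall EFGs it requires few pure plans, whatever the shape of the tree. Restricting the deviations, as linear swap regret does, is therefore necessary for a polynomial adversarial guarantee on every family of trees with a superpolynomial reduced normal form.

For general convex sets our characterization holds only up to distortion, and we do not know whether the distortion can be made polylogarithmic. For $0/1$-polytopes, a gap remains between $C^{O(1)}$ and $C^{O(\log C)}$ vertices. Our bounds concern adversarial learning and do not address self-play.

## Appendix A. Elementary Reductions

*Proof of Lemma 2.* The supremum of a sum is at most the sum of the suprema. Hence merging groups of plays of the same action cannot increase swap regret.

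For (1), restart a horizon-$T$ learner every $T$ rounds and pad the last segment with zero rewards. There are at most $1+\tau/T$ segments. The resulting learner is a mixture of deterministic learners, so its expected regret is at least $r$.

For (2), give the rewards $s\,(y_t\circ f)$ to a learner on $K$ and play the image of its distribution. Since $f$ is onto, both problems have the same best responses in value, up to the factor $s$. Passing to the image only merges groups.

For (3), replace each point by a fixed distribution on vertices with that mean. This preserves the total reward and splits each group proportionally. Then merge the groups that use the same vertex. ∎

## Appendix B. From Blocks to Swap Regret

We prove Theorem 4. Fix a deterministic learner. We compute regret with the unscaled rewards $y_t$ and rescale at the end. Call a node *kept* if Algorithm 1 does not delete it. The number $\tau$ of kept leaves is the $k$th generation of a branching process with offspring mean $3/2$ and variance $1/4$. Thus
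$$\mathbb E\tau=\mu,\qquad\mathbb E\tau^2=\mu^2+\mu(\mu-1)/3\le4\mu^2/3.$$
Every kept node has a kept leaf below it, so there are at most $\kappa\tau$ kept nodes.

### B.1 Clean plays

A node is *old* at the leaf $t$ if its subtree has a leaf strictly to the left of $t$. Otherwise it is *new*. A *play* is a pair $(t,a)$ with $t$ a kept leaf, and its mass is $\pi_t(a)$. The play is *clean* if both of the following hold.

- **(C1)** $|Z_v(a)|\le\theta$ for every kept node $v$ that is new at $t$.
- **(C2)** $|Z_v(x_u)|\le\theta$ for every $v\preceq t$ and every kept $u\ne v$.

Let $U$ be the total mass of unclean plays, and put $p=\theta/(\kappa^4MT)$. Condition on all coins. By Proposition 3, given the blocks outside the subtree of $v$, the law of $(Z_v,x_v)$ is at most $\kappa$ times the block law.

The distribution $\pi_t$ depends only on old blocks, and these lie outside the subtree of every new node. By (B2), each new node violates (C1) on expected mass at most $\kappa p$ in round $t$. The joint law of two distinct blocks is at most $\kappa^2$ times the product law. Hence each pair violates (C2) with probability at most $\kappa^2p$.

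Each round thus has expected unclean mass at most $\kappa\tau\,(\kappa p+(k+1)\kappa^2p)\le\kappa^4p\tau$. Averaging over the coins gives
$$\mathbb EU\le\kappa^4p\,\mathbb E\tau^2\le2\theta\mu/M.\tag{5}$$

### B.2 The regret of one action

Fix an action $a$. Let $m(v)$ be its clean mass below $v$, and let $m_a$ be its total clean mass. Put $\alpha_v=Z_v(a)$ if $Z_v(a)>\theta$, and $\alpha_v=0$ otherwise. Call $v$ *significant* if $\alpha_v>0$. Define
$$W(v)=w^{|v|}m(v),\qquad W^*=\max_vW(v)\ge m_a,\qquad r_a=W^*-\sum_v\alpha_vW(v).$$

Suppose $m_a>0$, and swap $a$ to $x_u$, where $u$ attains $W^*$. On a clean play,
$$y_t(x_u)\ge w^{|u|}\mathbf 1\{u\preceq t\}-\kappa\Gamma\theta,\qquad y_t(a)\le\sum_{v\preceq t}w^{|v|}\alpha_v+\kappa\Gamma\theta.$$
On an unclean play the swap loses at most $2\kappa\Gamma M$ per unit mass. We may also leave $a$ unchanged. Therefore $X=\sum_a(r_a)_+$ satisfies
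$$X\le\operatorname{SwapReg}+2\kappa\Gamma(\theta\tau+MU).\tag{6}$$

Let $t_0$ be the first round in which $a$ has positive clean mass. A significant node $v$ with $m(v)>0$ has a leaf at or after $t_0$. By (C1) it also has a leaf before $t_0$, so $v\preceq t_0$. These nodes therefore form a chain $u_1,u_2,\dots$ of increasing depth. By (3),
$$\sum_i\alpha_{u_i}\le1+\eta.\tag{7}$$

For any play $(t,a)$, form a set $I(t,a)$ as follows. Take the old significant nodes on the path to $t$, and remove the deepest one if $t$ lies below its right child. The play is *early* if $\sum_{v\in I(t,a)}\alpha_v\ge1/2$.

An internal node $v\preceq t$ is *closed* if it has no kept child to the right of the child containing $t$. The play is *sealed* if the closed nodes of $I(t,a)$ have total $\alpha$-weight at least $1/4$. Both claims below use $1-1/w\ge8\eta$.

**Claim 1.** *If $e_a$ is the mass of the clean early plays of $a$, then $r_a\ge\eta m_a-2\Gamma e_a$.*

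If the sum in (7) is less than $1/2$, then $r_a\ge W^*/2$ and we are done. Otherwise let $j$ be the first index with $\sum_{i\le j}\alpha_{u_i}\ge1/2$. Put $\beta=\sum_{i<j}\alpha_{u_i}<1/2$.

Consider a clean play below $u_j$ that is not early. All significant nodes on its path are old, and they include $u_1,\dots,u_j$. So $u_j$ must have been removed from $I(t,a)$. Hence the play lies below the right child of $u_j$, and below no $u_i$ with $i>j$.

It follows that the plays that are not early contribute at most
$$\Big(\beta+\frac{\alpha_{u_j}}w\Big)W^*\le\Big(1+\eta-(1+\eta-\beta)\big(1-\tfrac1w\big)\Big)W^*\le(1-3\eta)W^*$$
to $\sum_v\alpha_vW(v)$. By (7), early plays contribute at most $2\Gamma e_a$. This proves the claim.

**Claim 2.** *If $a$ has a clean sealed play $(t,a)$ of positive mass, then $r_a\ge\eta m_a$.*

Let $v\in I(t,a)$ be closed, and let $v'$ be its child containing $t$. If $v'$ is the left child, then the right child is deleted. If $v'$ is the right child, then $v$ is not the deepest old significant node on the path. So the subtree of $v'$ contains a kept significant node. That node is new throughout the left subtree of $v$, where (C1) therefore excludes clean plays of $a$.

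In both cases $m(v)=m(v')$, so $W(v)\le W^*/w$. These nodes have $\alpha$-weight at least $1/4$. By (7),
$$\sum_v\alpha_vW(v)\le\Big(1+\eta-\tfrac14\big(1-\tfrac1w\big)\Big)W^*\le(1-\eta)W^*.$$
This proves the claim.

### B.3 Summing over actions

Fix a leaf $t$. Condition on the old blocks, and on the coins of all right children that are old or lie on the path to $t$. This determines whether $t$ is kept, the distribution $\pi_t$, and each $I(t,a)$ with its weights.

A node of $I(t,a)$ is closed automatically if $t$ lies below its right child. Otherwise it is closed exactly when an unexposed fair coin shows tails. Every node of $I(t,a)$ is thus closed either under a given outcome of these coins or under the opposite outcome. So an early play is sealed with conditional probability at least $1/2$.

By Claim 2, the total sealed mass is at most $U+X/\eta$. Hence $\mathbb E\sum_ae_a\le2\,\mathbb EU+2\,\mathbb EX/\eta$. Summing Claim 1 over actions and taking expectations gives
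$$\eta(\mu-\mathbb EU)\le\mathbb EX+4\Gamma\,\mathbb EU+4\Gamma\,\mathbb EX/\eta.$$
With (2) and (5), this yields
$$\mathbb EX\ge\frac{\eta^2\mu}{5\Gamma}-\eta\,\mathbb EU\ge19\kappa\Gamma\theta\mu.$$
By (5) and (6), $\mathbb E\operatorname{SwapReg}\ge13\kappa\Gamma\theta\mu$. After rescaling, the expected regret is at least $13s\theta\mu/M$. Since $T\le\mu\le3T/2$, Lemma 2(1) gives $\rho(T)\ge s\theta T/M$. ∎

## Appendix C. Proof of the Gaussian Width Bound

We prove Lemma 5 in three steps. Take $\eta=1/(16k)$ in (2). Then $\Gamma\le e$ and $\theta=\Theta(k^{-3})$.

**A hard polytope.** Let $N_0=\lceil2\kappa^4T/\theta^2\rceil$. Random sign vectors and Hoeffding's inequality give $N_0$ unit vectors in $\mathbb R^n$ with pairwise inner products at most $\theta/2$ in absolute value, where $n=O(\theta^{-2}\log N_0)=O(k^7)$. Let $K'$ be their convex hull, with rewards $\langle y,\cdot\rangle$ for $y\in B_2$.

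Choose one of these vectors $u$ uniformly, and take the block $(\langle u,\cdot\rangle,u)$. Property (B1) holds with $M=s=1$. If $a=\sum_u\lambda_uu$ is a convex combination, then $|\langle u,a\rangle|\le\lambda_u+\theta/2$. This exceeds $\theta$ for at most $2/\theta$ vectors, which gives (B2).

The $k+1$ draws in (B3) are distinct except with probability at most $\kappa^2/N_0\le1/(k+3)$. For distinct draws, the convex function in (3) is at most $1+\kappa\theta/2\le1+\eta$ at every vertex. Theorem 4 now gives $\rho_{K'}(T)\ge\theta T$.

**Near-balls are hard.** Put $\xi=\theta^2/48$. Let $E\subseteq\mathbb R^{n+1}$ be compact and convex with $B_2\subseteq E\subseteq(1+\xi)B_2$. Allow reward vectors of norm at most $\sqrt2$.

A learner on $E$ gives a learner on $K'$. We feed it the vectors $(y_t,1)$. When it plays $a=(a',a_{n+1})$, we play a maximizer $\psi(a)$ of $\langle a',\cdot\rangle$ over $K'$.

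Suppose that $a$ has total mass $m_a>0$, regret $R_a$, and average reward vector $(\bar y,1)$. Let $u=(u',u_{n+1})$ be the unit vector in that direction. Since $u\in E$ and $\|(\bar y,1)\|_2\ge1$, we have $1-\langle a,u\rangle\le R_a/m_a$. Hence
$$\|a-u\|_2^2\le3\xi+2R_a/m_a.$$
For every $x\in K'$, optimality of $\psi(a)$ gives
$$\langle\bar y,x-\psi(a)\rangle\le\|(\bar y,1)\|_2\,\langle u'-a',x-\psi(a)\rangle\le2\sqrt2\,\|a-u\|_2.$$
Multiply by $m_a$, sum over $a$, and apply Cauchy–Schwarz and Jensen. We obtain
$$\theta^2\le\big(\rho_{K'}(T)/T\big)^2\le24\xi+16\rho_E(T)/T.$$
Therefore $\rho_E(T)\ge\theta^2T/32$.

**Mapping onto a near-ball.** Let $F\subseteq\mathbb R^m$ be the image in the lemma, with radius $r$ and Gaussian width $\omega$. Let $G$ be an $(n+1)\times m$ standard Gaussian matrix. The Dvoretzky–Milman theorem (Vershynin, 2018, Thm. 11.3.3) states that, with probability at least $0.99$,
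$$(\omega-\Delta)B_2\subseteq GF\subseteq(\omega+\Delta)B_2,\qquad\Delta=O(r\sqrt n).$$
By Markov's inequality we may also require $\|G\|_{\mathrm F}^2\le2m(n+1)$.

We have $\sqrt n/\xi=O(k^{9.5})$ and $\omega>Qr$. A large enough $c_1$ thus ensures $\Delta\le\xi\omega/3$ and $\omega-\Delta\ge1$. Then $E=GF/(\omega-\Delta)$ is a near-ball as above.

A reward on $E$ pulls back to a combination of the $z_i$ whose coefficients have $\ell_1$ norm at most $2m\sqrt{n+1}$. By Lemma 2(2),
$$\rho(T)\ge\frac{s\theta^2T}{64m\sqrt{n+1}}\ge\frac{sT}{Qm}.\qquad∎$$

## Appendix D. From Spikes to Blocks

We prove Theorem 6. Set
$$\eta=\min\Big\{\frac1{16},\frac{\log k}{\sqrt k}\Big\},\qquad J=8(k+1)(k+3).$$
Let $L$ be the least integer with $(1+\eta)^L>32Q^2$, and put $M=J^L$. Then $L=O(\sqrt k)$. Each of $M$, $\Gamma$ and $1/\theta$ is $\exp(O(\sqrt k\log k))$. We choose $c_0$ so that
$$\Lambda\ge2\kappa^4M^2Q/\theta.\tag{8}$$

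If Lemma 5 applies to some list of at most $M$ spikes from the support, then $\rho(T)\ge sT/(QM)$ and we are done. Assume that it does not. Every such list has radius $r\ge1$, so its Gaussian width satisfies $\omega\le Qr$.

### D.1 Bounded growth

For $m\le M$ independent spikes, let
$$Y_m=\max_a\sum_{i\le m}z_i(a)_+,\qquad\bar Y_m=\max_a\sum_{i\le m}|z_i(a)|.$$
Then $r^2\le\bar Y_m$. Also $m\,\mathbb E|z(a)|\le2M/\Lambda\le1$ for every $a$.

Let $\sigma_i$ be independent uniform signs. We apply symmetrization, the contraction inequality, and the comparison of Rademacher with Gaussian averages (Ledoux and Talagrand, 1991):
$$\begin{aligned}\mathbb E\bar Y_m&\le1+2\,\mathbb E\max_a\sum_i\sigma_i|z_i(a)|\le1+2\,\mathbb E\max_a\sum_i\sigma_iz_i(a)\\&\le1+\sqrt{2\pi}\,\mathbb E\omega\le1+3Q\sqrt{\mathbb E\bar Y_m}.\end{aligned}$$
Hence $\mathbb EY_m\le\mathbb E\bar Y_m\le16Q^2$.

Let $\lambda(m)$ be a median of $Y_m$. Then $1\le\lambda(m)\le32Q^2$. By the choice of $L$, some $m\in\{1,J,\dots,J^{L-1}\}$ satisfies
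$$\lambda(Jm)\le(1+\eta)\lambda(m).\tag{9}$$

### D.2 The block law

Call a group of $m$ spikes *successful* if $Y_m\ge\lambda(m)$. This has probability at least $1/2$. Draw a group conditioned on success, let $x$ attain $Y_m$, and set
$$Z=\frac1{\lambda(m)}\sum_{i:\,z_i(x)>0}z_i.$$
Property (B1) follows from $\lambda(m)\ge1$ and $m\le M$.

If $|Z(a)|>\theta\ge M/\Lambda$, then some $|z_i(a)|$ exceeds $1/\Lambda$. After conditioning, this has probability at most $2M/(\Lambda T)$. So (8) gives (B2).

For (B3), let $q$ be the probability that $k+1$ independent blocks violate (3). Split $Jm$ independent spikes into $J$ groups. By Chebyshev's inequality, at least $J/4$ groups succeed with probability at least $3/4$. Given which groups succeed, the first $J/4$ successful groups yield independent blocks. They form $2(k+3)$ disjoint tuples of size $k+1$.

Every block satisfies $Z(a)_+\le\lambda(m)^{-1}\sum_iz_i(a)_+$, where the sum is over its group. If any tuple violates (3), then (9) gives $Y_{Jm}>\lambda(Jm)$. This event has probability at most $1/2$, so
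$$\tfrac34\big(1-(1-q)^{2(k+3)}\big)\le\tfrac12.$$
Thus $q\le\log3/(2(k+3))\le1/(k+3)$, which is (B3). Theorem 4 and (8) give $\rho(T)\ge s\theta T/M\ge sT/\Lambda$. ∎

## Appendix E. Symmetric Polytopes and Concept Classes

*Proof of Corollary 8(1).* We use the argument of Figiel et al. (1977). By John's theorem, assume $K=-K$ and $K\subseteq B_2\subseteq\sqrt d\,K$. Take $P$ and $R$ from Theorem 1(1), and let $N$ be the number of vertices of $P$.

Let $h_K$ be the support function of $K$, and let $\|\cdot\|_K$ be the norm with unit ball $K$. The Gaussian maximal inequality gives
$$\mathbb E\,h_K(g)\le R\sqrt{2\log(2N)},\qquad\mathbb E\|g\|_K\le\sqrt{2d\log F}.$$
Since $\|g\|_2^2\le h_K(g)\|g\|_K$, the product of these expectations is at least $(\mathbb E\|g\|_2)^2\ge d/2$. Therefore $d\le16R^2\log(2N)\log F=C^{o(1)}\log F$. ∎

*Proof of Corollary 8(2).* As in Lemma 2(2), it suffices to prove the bound for the convex hull of the restriction of $H$ to a finite set of points. If $H$ shatters $T$ points, present them with independent uniform signs. The expected external regret is then $T/2$.

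Otherwise $H$ has finite VC dimension, and so does its dual class (Assouad, 1983). Put $q=1/(\Lambda^2T)$. The packing bound of Dudley (1978) gives a number $n$ with the following property. For every finitely supported distribution on $H$, any $n$ points contain a pair with $\Pr_h(h(x)\ne h(x'))\le q$.

Since $H$ is infinite, we can choose $n$ points that it distinguishes pairwise. As in Chazelle and Welzl (1989), we pass to a distribution on pairs. The minimax theorem gives one that every $h$ separates with probability at most $q$.

Order each pair so that $z(a)=a(x)-a(x')$ has maximum one. By convexity, $\mathbb E|z(a)|\le q$ for every mixture $a$. Markov's inequality shows that this is a $(1/\Lambda,1/(\Lambda T))$-spike law of scale $1/2$. Theorem 6 gives the lower bound. Finite classes have regret $O(\sqrt T)$ by (1). ∎

## Appendix F. Proof of the Hypercube Lower Bound

We prove Theorem 10. By Lemma 2(3), the learner plays vertices. We fix its internal randomness.

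### F.1 The reward sequence

Take a tree of depth $2h$. Nodes of depth less than $h$ have $B$ children, and all other internal nodes have one child. Its $T=B^h$ leaves are the rounds, in left-to-right order.

Give each node other than the root $\ell$ independent uniform *literals* $(j,\sigma)\in[n]\times\{-1,1\}$. Let $z_v(a)$ be the sum of $\sigma a_j$ over the literals of $v$. Put
$$\gamma=\frac1{4\ell},\qquad y_t=\sum_{v\preceq t}\gamma^{|v|}z_v,\qquad\varepsilon=\gamma^{2h}.$$
Then $|y_t|\le\ell\gamma/(1-\gamma)\le1/3$ on the cube.

A vertex $a$ is *dominated at $t$* if some vertex $b$ has $y_{t'}(b)-y_{t'}(a)\ge\varepsilon$ for all $t'\ge t$. We will show that, for each $a$ and $t$,
$$\Pr(a\text{ is not dominated at }t\mid y_1,\dots,y_{t-1})\le\varepsilon/4.\tag{10}$$

This implies the theorem. Swap each $a$ to a vertex that dominates it at the first round where one exists, and leave it unchanged if there is no such round. The swap gains at least $\varepsilon$ whenever $a$ is dominated, and loses at most one otherwise. By (10), the expected gain per round is at least $\varepsilon(1-\varepsilon/4)-\varepsilon/4\ge\varepsilon/2$.

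### F.2 Exploring the future

Fix $t$ and $a$. Condition on the literals of all nodes that have a leaf before $t$. The *future tree* consists of the nodes that have a leaf at or after $t$. Let $U_0$ consist of the root and the conditioned nodes of the future tree. These lie on the path to $t$ at depths less than $h$, so $|U_0|\le h$. All other literals of the future tree are still independent and uniform.

For a subtree $U\supseteq U_0$ of the future tree, let $\partial U$ be the set of its children in the future tree that are not in $U$. A literal is *private* if no other literal of $U\cup\partial U$ has the same coordinate. A node is *good* if it has a private literal $(j,\sigma)$ with $a_j=-\sigma$.

Start from $U=U_0$. While $\partial U$ has a node that is not good, add one such node to $U$. Declare failure after $h$ additions.

Suppose that the process stops earlier. Then $U$ contains no leaf and every node of $\partial U$ is good. Obtain $b$ from $a$ by flipping one private violated coordinate for each node of $\partial U$. This leaves $z_v$ unchanged for $v\in U$, and raises it by two for $v\in\partial U$.

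The path to any leaf $t'\ge t$ leaves $U$ through a node of $\partial U$, at some depth $i\le2h$. Each deeper node loses at most $2\ell$. Thus
$$y_{t'}(b)-y_{t'}(a)\ge2\gamma^i\Big(1-\frac{\ell\gamma}{1-\gamma}\Big)\ge\gamma^i\ge\varepsilon.$$
Hence $a$ is dominated at $t$.

### F.3 The failure probability

A node that is not good stays so as $U$ grows. Failure therefore gives a subtree $U=U_0\cup A$, with $|A|=h$, in which no node of $A$ is good. A $B$-ary tree has at most $(eB)^r$ subtrees of size $r$ containing the root. So there are at most $(eB)^{2h}$ candidates for $U$.

Fix a candidate. The set $U\cup\partial U$ carries at most $2hB\ell\le n/256$ literals. Expose the coordinates outside $A$ first, and then the $h\ell$ coordinates in $A$ one at a time. Each of the latter repeats an exposed coordinate with conditional probability at most $2^{-8}$. The probability of at least $h\ell/4$ repeats is therefore at most $2^{h\ell}2^{-2h\ell}=2^{-h\ell}$.

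A literal of $A$ that is not private is either a repeat or the first occurrence of a coordinate that is later repeated. With fewer than $h\ell/4$ repeats, at least $h\ell/2$ literals of $A$ are thus private. If no node of $A$ is good, all their signs agree with $a$. Signs are independent of coordinates, so this has probability at most $2^{-h\ell/2}$.

The failure probability is at most
$$2(eB)^{2h}2^{-h\ell/2}=2\varepsilon\big(16e^2\ell^2\,2^{-\ell/4}\big)^h\le\varepsilon/4,$$
because $16e^2\ell^22^{-\ell/4}\le1/8$ for $\ell\ge96$. This proves (10). ∎

## Appendix G. An Easy Polytope with Many Vertices

We prove Proposition 11. By Hoeffding's inequality, a Hamming ball of radius $d/4$ contains at most an $e^{-d/8}$ fraction of $\{-1,1\}^d$. Greedy selection therefore gives a code $\mathcal C$ of size at least $e^{d/8}$ whose distinct words agree in at most $3d/4$ coordinates. Define
$$K=\operatorname{conv}\Big(\{\pm e_1,\dots,\pm e_d\}\cup\{v_u:u\in\mathcal C\}\Big),\qquad v_u=\frac{4u}{3d}.$$
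Call the points $\pm e_j$ *coarse* and the points $v_u$ *fine*. Distinct codewords satisfy $\|u+u'\|_1\le3d/2$. Hence the midpoint of two distinct fine points has $\ell_1$ norm at most one, and it is a mixture of coarse points.

**Many vertices are needed.** The reward $\frac34\langle u,\cdot\rangle$ is standard and equals one at $v_u$. For $\varepsilon<1/4$, every $\varepsilon$-best response $x$ has $\langle u,x\rangle>1$. For distinct codewords, $\langle u+u',x\rangle\le2$ at every coarse and fine point, and hence on all of $K$. No point serves two codewords, so $N(1,\varepsilon)\ge|\mathcal C|$.

**The learner.** Every point of $K$ is a mixture of coarse points and at most one fine point. To see this, repeatedly take two fine points in a mixture and move the smaller of their weights from each to their midpoint.

We use the Blum–Mansour construction. Each coarse or fine point $a$ has its own copy of Hedge, which receives the rewards $\pi_t(a)y_t$.

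- The copy at a coarse point competes with all coarse and fine points. It updates once every $\lceil\sqrt T\rceil$ rounds. Its recommendation is rewritten as a mixture with the same mean and at most one fine point.
- The copy at a fine point competes with that point and the $2d$ coarse points. Its learning rate is $\nu=T^{-1/4}$.

The learner plays a stationary distribution $\pi_t$ of the Markov chain defined by these recommendations. A fine point that no coarse copy recommends is transient. So only $O(d\sqrt T)$ fine points ever receive positive mass.

Each coarse copy faces $O(\sqrt T)$ batches with reward range $O(\sqrt T)$, and it has $2^{O(d)}$ experts. Its regret is $O(\sqrt d\,T^{3/4})$. Each fine copy that is used has regret $O\big(\log(2d+1)/\nu+\nu\sum_t\pi_t(a)^2\big)$. The sum of all these regrets is $O(d^{3/2}T^{3/4})$.

By stationarity, this sum bounds the gain of every deviation that sends each fine point to itself or to a mixture of coarse points. A swap from a fine point $v$ to another fine point $v'$ gains exactly twice as much as the swap from $v$ to $(v+v')/2$. The full swap regret is therefore at most twice this bound. ∎
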